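\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Diff}{\mathrm{Diff}}\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Th}{\mathrm{Th}}
\newcommand{\vol}{\mathrm{vol}}\newcommand{\val}{\mathrm{val}}
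\newcommand{\col}{\mathrm{col}}\newcommand{\GC}{\mathrm{GC}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\title{On the unstable cohomology of Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55R40, 57S05, 55P62, 18G85}
\keywords{Torelli groups, diffeomorphism groups, graph complexes, configuration space integrals}

\begin{document}

\begin{abstract}
We construct a Sullivan model, spanned by labelled graphs, for the classifying space of the Torelli group of $\#^g S^n\times S^n$ relative to a disc, for $2n\geq 6$. It is valid for every genus and in every degree, and so removes the stable range from the calculation of Kupers and Randal-Williams. In genus zero it expresses all rational homotopy groups of $B\Diff_\partial(D^{2n})$ in terms of Kontsevich's graph complex.
\end{abstract}

\maketitle
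\tableofcontents

\section{Introduction}

The Torelli group of a surface consists of the mapping classes which act trivially on homology, and its rational cohomology is a ring with an action of a symplectic group. Similar definitions can be made for the manifolds $W_g=\#^g S^n\times S^n$. Write $\Diff(W_g,D^{2n})$ for the topological group of diffeomorphisms fixing a neighbourhood of a disc. Its action on $H_n(W_g;\bZ)$ has a kernel $\Tor(W_g,D^{2n})$, the \emph{Torelli group}, and an image $G'_g$, which has finite index in $\mathrm{Sp}_{2g}(\bZ)$ or $\mathrm{O}_{g,g}(\bZ)$.

For $2n\geq6$, Kupers and Randal-Williams \cite{KRW,KRWalg} determined $H^*(B\Tor(W_g,D^{2n});\bQ)$ in degrees which are small compared with $g$. For $2n=2$ their calculation depended on a finiteness conjecture, which Gaifullin \cite{Gai} has since proved. In this paper we take $2n\geq 6$ throughout, and describe this ring, together with the rational homotopy type behind it, with no restriction on the genus or the degree.

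\subsection{The stable cohomology}

Let $H(g)=H^n(W_g;\bQ)$, with a basis $\{a_i\}$ and the dual basis defined by $\langle a_i^\#\cdot a_j,[W_g]\rangle=\delta_{ij}$. Let
\[\cV=\bQ[e,p_{\lceil (n+1)/4\rceil},\ldots,p_{n-1}],\qquad |e|=2n,\quad |p_i|=4i.\]
Let $\cL_i\in\cV$ be the Hirzebruch polynomial, with $p_n$ replaced by $e^2$ and the other missing Pontrjagin classes replaced by zero.

Define $R_g$ to be the graded-commutative algebra generated by symbols $\kappa_c(v_1\otimes\cdots\otimes v_r)$ of degree $|c|+n(r-2)>0$, for homogeneous $c\in\cV$ and $v_i\in H(g)$. These are multilinear, are graded-symmetric in the $v_i$ (which have degree $n$), and satisfy
\begin{equation}\label{eq:rel}
\begin{gathered}
\sum_i\kappa_c(v\otimes a_i)\,\kappa_{c'}(a_i^\#\otimes v')=\kappa_{cc'}(v\otimes v'),\\
\sum_i\kappa_c(v\otimes a_i\otimes a_i^\#)=\kappa_{ec}(v),\qquad \kappa_{\cL_i}=0\quad(4i>2n),
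\end{gathered}
\end{equation}
for tensors $v$ and $v'$. Let $\pi\colon E\to B\Tor(W_g,D^{2n})$ be the universal bundle, and let $\iota(v)\in H^n(E;\bQ)$ be the class which restricts to $v\in H(g)$ on a fibre and to zero on the section given by the disc. The twisted Miller--Morita--Mumford classes $\int_\pi c(T_\pi E)\iota(v_1)\cdots\iota(v_r)$ define a ring homomorphism
\[\Psi\colon R_g\lra H^*(B\Tor(W_g,D^{2n});\bQ).\]

\begin{theorem}[{\cite[Theorem A]{KRW}, \cite[Theorem A]{KRWalg}}]\label{thm:KRW}
The map $\Psi$ is an isomorphism in a range of degrees tending to infinity with $g$.
\end{theorem}

The range given in \cite{KRW} is $*\leq (g-3)/2$. The argument passes through Borel's stability theorem for $G'_g$, so improved homological stability alone cannot take it beyond degree about $g$.

\subsection{The graph complex}

Think of $\kappa_c(v_1\otimes\cdots\otimes v_r)$ as a vertex labelled by $c$, with legs decorated by the $v_i$. Allow such vertices to be joined by edges, each of which lowers the degree by one. Define a differential by summing, over all edges, the result of contracting the edge minus the result of cutting it and inserting $\sum_i a_i\otimes a_i^\#$. Contracting a loop multiplies the label by $e$. Finally, adjoin generators $y_i$ with $dy_i=\kappa_{\cL_i}$. This gives a commutative differential graded algebra (cdga) $\cG_g$, defined precisely in Section \ref{sec:graphs}.

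The \emph{height} of a monomial is the number of its edges plus the number of its $y_i$'s. The cohomology of $\cG_g$ is graded by height, and its height zero part is $R_g$. We write $A_{PL}$ for Sullivan's rational polynomial forms.

\begin{atheorem}\label{thm:A}
Let $2n\geq 6$ and $g\geq0$. There is a quasi-isomorphism of rational cdga's
\[\cG_g\lra A_{PL}(B\Tor(W_g,D^{2n})).\]
The induced ring isomorphism $H^*(\cG_g)\cong H^*(B\Tor(W_g,D^{2n});\bQ)$, which holds in all degrees, is $G'_g$-equivariant and restricts to $\Psi$ on $R_g$.
\end{atheorem}

\begin{remark}\mbox{}
\begin{enumerate}[(i)]
\item The complex $\cG_g$ is finite-dimensional in each degree, so each cohomology group is given by a finite calculation. We do not give a closed formula, as this would require knowing Kontsevich's graph homology.
\item For $j\geq2$ the group $\pi_j(B\Diff(W_g,D^{2n}))\otimes\bQ$ is dual to the $j$th cohomology of the indecomposables of $\cG_g$, which are spanned by the connected graphs and the $y_i$.
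\item The analogue for $2n=2$ is false, because the total cohomology is then infinite-dimensional in some degree \cite{Aki}. We say nothing about $2n=4$.
\end{enumerate}
\end{remark}

\subsection{The ring presentation}

Theorem \ref{thm:A} shows that the relations \eqref{eq:rel} are complete for every genus. It also gives a range for Theorem \ref{thm:KRW} whose slope grows with the dimension. Put
\[\nu(n,g)=\begin{cases}\tfrac n3(g+2)-1&\text{if $n$ is odd,}\\ (n-\tfrac32)(g+1)&\text{if $n$ is even.}\end{cases}\]

\begin{atheorem}\label{thm:B}
Let $2n\geq6$ and $g\geq0$.
\begin{enumerate}[(i)]
\item The map $\Psi$ is a split injection of rings, in all degrees.
\item It is an isomorphism in degrees $*<\nu(n,g)$.
\item If $n$ is odd and $g\geq2$, then it is not surjective in degree $ng-1$.
\end{enumerate}
\end{atheorem}

For odd $n$ the slope in (ii) is therefore optimal up to a factor of three. We have not determined the exact first degree in which $\Psi$ fails to be onto, though Theorem \ref{thm:A} makes this a purely algebraic question.

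\subsection{Diffeomorphisms of discs}

In genus zero the Torelli group is $\Diff_\partial(D^{2n})$. Let $\GC_{2n}$ be Kontsevich's complex of connected graphs with all valences at least three. A graph with $k$ vertices and $h$ edges has degree $(2n-1)h-2nk$, and is oriented by an ordering of its edges. The differential contracts the edges which are not loops. We allow loops; forbidding them does not change the cohomology \cite[Proposition 3.4]{Wil}.

\begin{atheorem}\label{thm:C}
For $2n\geq6$ and all $j\geq1$ we have
\[\pi_j(B\Diff_\partial(D^{2n}))\otimes\bQ\cong H^j(\GC_{2n})^\vee\oplus
\begin{cases}\bQ&\text{if $j\geq 2n-1$ and $j\equiv 2n-1 \bmod 4$,}\\0&\text{otherwise.}\end{cases}\]
\end{atheorem}

These groups were calculated for $j\leq 4n-10$, and outside certain bands of degrees, by Kupers and Randal-Williams \cite{KRWdisc}. The bands were narrowed in \cite{KRWlie}. The second summand occurs in the degrees of the classes discovered by Weiss \cite{Wei}. Watanabe \cite{Wat} realised the trivalent part of the first summand, and Botvinnik and Watanabe \cite{BW} treat graphs of bounded excess in large dimensions. Theorem \ref{thm:C} is the answer suggested by the discussion in Randal-Williams' survey \cite{RW}. We recall announcements by Krannich and Kupers of work in this direction using embedding calculus, but know of no written account.

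\subsection{The method}

Configuration space integrals give a map from $\cG_g$ to the real differential forms on the Torelli space. By Theorem \ref{thm:KRW} it is an equivalence in a stable range. Now attach $k$ manifolds of very large genus to $W_g\setminus\mathrm{int}(D^{2n})$. This gives a $k$-cube of Torelli spaces in which every vertex except the initial one is in the stable range. The multiple disjunction theorem of Goodwillie and Klein \cite{GK} says that this cube is highly cartesian, with an estimate \emph{independent of the genera}. The same is true of the cube of graph complexes, so the stable result implies the unstable one. Most of our work goes into making the integrals compatible with the cube.

Several ingredients come from elsewhere. The idea of studying discs through manifolds of large genus is due to Weiss \cite{Wei}. The integrals are Kontsevich's \cite{Kon}, with legs and loops treated as by Campos and Willwacher \cite{CW}, and we localise them by degree counts in the spirit of Kuperberg and Thurston \cite{KT}. Without labels and $y_i$'s, $\cG_g$ is the Chevalley--Eilenberg complex of a Lie algebra of graphs studied by Felder, Naef and Willwacher \cite{FNW}. They prove a stable vanishing theorem of the same kind as Proposition \ref{prop:vanish}, and related complexes appear in \cite{KRWlie}. Proposition \ref{prop:anomaly} is a version, at the level of forms, of a theorem of Khoroshkin and Willwacher \cite{KW}. Its proof uses Schwinger parameters, as in \cite{BH,WW}.

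\section{Some algebra of graphs}\label{sec:graphs}

\subsection{The definition}

Write $H=H(g)$. For a finite set $A$, let $\cF(A)$ be the free graded-commutative algebra on the following symbols, where $x,y\in A$ need not be distinct:
\begin{enumerate}[(i)]
\item $u_x$, of degree $|u|$, for each polynomial generator $u$ of $\cV$;
\item $v_x$, of degree $n$, depending linearly on $v\in H$;
\item $P_{xy}=P_{yx}$, of degree $2n-1$.
\end{enumerate}
We call a monomial a \emph{graph} with vertex set $A$. The factors $P_{xy}$ are its \emph{edges}, the factors $v_x$ are its \emph{legs}, and the product of the factors $u_x$ is the \emph{label} $c(x)$ of $x$. The valence $\val(x)$ counts legs and ends of edges. The \emph{weight} of $x$ is
\[w(x)=|c(x)|+n(\val(x)-2).\]
From now on we only consider graphs in which all vertices have positive weight.

Let $\cG^\circ(H)$ be the sum over $k\geq0$ of the $\Sigma_k$-coinvariants of the span of such graphs in $\cF(\{1,\ldots,k\})$, with degrees lowered by $2nk$. A graph with $h$ edges then has degree $\sum_x w(x)-h$. Under disjoint union, $\cG^\circ(H)$ is the free graded-commutative algebra on the span of the connected graphs. Put
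\begin{equation}\label{eq:d}
d\Gamma=\sum_{\{x,y\}}(\delta_{xy}-\omega_{xy})\frac{\partial\Gamma}{\partial P_{xy}},\qquad \omega_{xy}=\sum_i (a_i)_x(a_i^\#)_y.
\end{equation}
Here $\delta_{xx}$ is multiplication by $e_x$, and for $x\neq y$ the operator $\delta_{xy}$ identifies the vertices $x$ and $y$. We call $\delta$ \emph{contraction} and $\omega$ \emph{cutting}. Weights add when vertices are identified and are otherwise unchanged, so they remain positive. Operations on two different edges commute and each removes an odd symbol, so $d^2=0$.

We write $\kappa_c(v_1\otimes\cdots\otimes v_r)$ for the graph with one vertex and no edges, and set
\[\cG(H)=\cG^\circ(H)\otimes\Lambda[y_i\mid 4i>2n],\qquad |y_i|=4i-2n-1,\qquad dy_i=\kappa_{\cL_i}.\]
Thus $\cG_g=\cG(H(g))$. The differential lowers height by one, so $\cG(H)$ is a Sullivan algebra. The differentials of the generators of height one are the relations \eqref{eq:rel}, so the cohomology in height zero is $R_g$. An orthogonal projection $H\oplus H'\to H$ induces a map of cdga's $\cG(H\oplus H')\to\cG(H)$.

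We write $Q\cA$ for the complex of indecomposables of a Sullivan algebra $\cA$. A map of connected Sullivan algebras is a quasi-isomorphism if and only if it is one on $Q$ \cite[Proposition 14.13]{FHT}. We also use the theorem of Berglund and Bergstr\"om \cite{BB} that every monomial of degree $4i$ in the Pontrjagin classes has non-zero coefficient in the $i$th Hirzebruch polynomial.

\subsection{Degrees}

If $b(x)$ ends of edges meet at $x$, put $s(x)=w(x)-b(x)/2$. The degree of a graph is $\sum_x s(x)$.

\begin{lemma}\label{lem:degrees}\mbox{}
\begin{enumerate}[(i)]
\item We have $s(x)\geq 3/2$ unless $x$ is univalent with label $p_{(n+1)/4}$, in which case $s(x)\geq1/2$. In particular $\cG(H)$ is connected and of finite type.
\item A connected graph with $l$ legs has degree at least $(n-1)l-2n+3$.
\item If $n\equiv3 \bmod 4$ then the cocycles $\kappa_{p_{(n+1)/4}}(a_i)$ form a basis of $H^1(Q\cG(H))$ and of $H^1(\cG(H))$. Otherwise these groups vanish.
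\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $c(x)=1$ then $\val(x)\geq3$, so $s(x)\geq n-3/2$. Otherwise $|c(x)|\geq n+1$. Then $s(x)\geq|c(x)|-1$ if $\val(x)\geq2$, and $s(x)\geq|c(x)|-n-1/2$ if $\val(x)=1$. If $\val(x)=0$ then $s(x)$ is positive and even.

(ii) With $k$ vertices and first Betti number $\beta$, the degree is $\sum_x|c(x)|+nl+(2n-1)(\beta-1)-k$. Summing the inequality $1\leq|c(x)|+\val(x)-2$ gives $k\leq\sum_x|c(x)|+l+2(\beta-1)$. So the degree is at least $(n-1)l+(2n-3)(\beta-1)$.

(iii) Write $p=p_{(n+1)/4}$ when this exists. By (i) the only possible generators of degree one are the $\kappa_p(a_i)$, the edge with both ends labelled by $p$, and $y_{(n+1)/2}$. In $Q\cG(H)$ the last two have differentials $\kappa_{p^2}$ and $\kappa_{\cL_{(n+1)/2}}$. These are linearly independent, since $\cL_{(n+1)/2}$ involves the generator $p_{(n+1)/2}$.
\end{proof}

\subsection{Removing labels}

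For a set $\Pi$ of polynomial generators of $\cV$, let $Q_\Pi\subset Q\cG^\circ(H)$ be the subcomplex spanned by the connected graphs in which some label is divisible by an element of $\Pi$.

\begin{lemma}\label{lem:labels}
The cohomology of $Q_\Pi$ has a basis consisting of the $\kappa_u(a_i)$ with $u\in\Pi$ and the $\kappa_u$ with $u\in\Pi$ and $|u|>2n$.
\end{lemma}

\begin{proof}
The listed graphs are cocycles; call them exceptional. Filter by first Betti number. The associated graded differential only contracts edges which are not loops, and it suffices to show that the non-exceptional graphs are acyclic for it.

Regard each factor $u_x$ as a marking at $x$. The multiset of markings is preserved by this differential. As coinvariants for finite groups are exact, we may make the markings distinguishable, and we single out one of them which lies in $\Pi$. Call a graph an \emph{antenna} if that marking is alone at a univalent vertex which is the end of an edge.

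All generators of $\cV$ have degree $>n$. Hence a vertex with $\val(x)>0$ has positive weight exactly when it is marked or $\val(x)\geq3$, and so does any vertex with two markings. It follows that the non-exceptional graphs which are not antennas span a subcomplex. It also follows that contracting the edge of the antenna is a bijection from antennas to these graphs, whose inverse pulls the marking out along a new edge. Our complex is thus the mapping cone of an isomorphism.
\end{proof}

\subsection{Vanishing in positive height}

\begin{proposition}\label{prop:vanish}
In degrees $*<\nu(n,g)$ the cohomology of $\cG_g$ is concentrated in height zero.
\end{proposition}

\begin{proof}
We first remove the labels of low degree. Let $\Pi$ consist of the generators of degree $<2n$, and let $\cG'$ be defined like $\cG_g$ but with labels in $\cV'=\cV/(\Pi)$. Let $S\subset\cG_g$ be the free subalgebra generated by the cocycles $\kappa_u(a_i)$ with $u\in\Pi$, and let $S^+$ be its augmentation ideal. By Lemma \ref{lem:labels} the map $\cG_g/(S^+)\to\cG'$ is a quasi-isomorphism on indecomposables, and hence a quasi-isomorphism. Filtering by powers of $(S^+)$ shows that $H^*(\cG_g)$ is a subquotient of $S\otimes H^*(\cG')$ in each degree and height. So it is enough to treat $\cG'$.

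Every integer $i>n/2$ is a sum of integers in $[n/2,n]$, so $\cL_i\neq0$ in $\cV'$. Every non-trivial label in $\cV'$ has degree $\geq2n$, so
\begin{equation}\label{eq:wt}
w(x)\geq n\max(1,\val(x)/3)\qquad\text{whenever }\val(x)>0.
\end{equation}

Filter $\cG'$ by $q=\sum_x\val(x)$, which contraction lowers by two. The associated graded complex is
\[\Big(\bQ[\kappa_c\mid |c|>2n]\otimes\Lambda[y_i]\Big)\otimes\bigoplus_{q\geq 0}\cP(q)\otimes_{\Sigma_q}K(q).\]
Here $\cP(q)$ is the permutation module on partitions of $\{1,\ldots,q\}$ into non-empty labelled parts of positive weight. The complex $K(q)$ is spanned by the monomials in the $v_x$ and $P_{xy}$ in which each of $1,\ldots,q$ occurs exactly once, and its differential is cutting. The $\kappa_{\cL_i}$ are non-zero linear forms of distinct degrees, so the first factor has cohomology only in height zero.

For a vector space $U$, Schur--Weyl duality takes the complexes $K(q)\otimes\mathrm{sign}^{\otimes n}$ to
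\[\Sym(U\otimes H)\otimes\Lambda(\Sym^2U)\quad(n\text{ even}),\qquad \Sym(U\otimes H)\otimes\Lambda(\Lambda^2U)\quad(n\text{ odd}).\]
This is the Koszul complex of the equations saying that a linear map $U\to H$ has isotropic image; its isotypic parts are the Littlewood complexes of \cite{SSW}. The isotropic maps of rank $r$ and nullity $t$ form a variety whose codimension, minus the number of equations, is
\[t\Big(2(g-r)-\tfrac{t+(-1)^n}{2}\Big).\]
This is non-negative if $\dim U\leq g$ for $n$ even, and if $\dim U\leq g+1$ for $n$ odd. In these cases the equations form a regular sequence. Therefore, if the irreducible representation $S^\lambda$ occurs in the cohomology of $K(q)\otimes\mathrm{sign}^{\otimes n}$ in height $h>0$, then $\lambda$ has at least $g+1$ rows for $n$ even, and at least $g+2$ rows for $n$ odd.

Suppose such a $\lambda$ contributes through the summand of $\cP(q)$ generated by a labelled partition with $k$ parts and total weight $w$. The resulting class has degree $w-h$. We have $2h\leq q$, and by \eqref{eq:wt} we have $w\geq nk$ and $w\geq nq/3$.

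If $n$ is even, the summand is a quotient of a Young permutation module with $k$ blocks. So $\lambda$ has at most $k$ rows, and $k\geq g+1$. Thus $w-h\geq w(1-\frac{3}{2n})\geq(n-\frac32)(g+1)$.

If $n$ is odd, then $\lambda$ contains a partition $\mu$ of $2h$ which occurs in $\Lambda^h(\Lambda^2U)$. These partitions have the Frobenius form $(\alpha_1,\alpha_2,\ldots\mid\alpha_1+1,\alpha_2+1,\ldots)$ \cite[I.8]{Mac}, so $\mu$ has at most $h+1$ rows. Hence $\lambda$ has at least $h-1$ boxes outside its first column, and $q\geq g+1+h$. As $n\geq3$ and $h\geq1$, we get $w-h\geq\frac n3(g+1+h)-h\geq\frac n3(g+2)-1$.
\end{proof}

\section{Configuration space integrals}

For a simplicial set $X$ we write $\Omega^*(X)$ for the cdga of compatible smooth real forms on its simplices.

\subsection{A vanishing theorem}

Let $\xi$ be an oriented vector bundle of even rank with a metric and a metric connection $\nabla$ of curvature $F$. Its Mathai--Quillen form \cite[Section 1.6]{BGV} is
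\[\Th(\xi)=C\int^B\exp\big(-\tfrac12|z|^2-\sqrt{-1}\,\nabla z-F\big).\]
Here $z$ is the tautological section, the exponent is a form on the total space with values in $\Lambda^*\xi$, the Berezin integral $\int^B$ extracts the top exterior power, and the constant $C$ makes the fibre integral equal to $1$. This form is closed, is multiplicative under direct sums, and restricts on the zero section to the Euler form $e(\xi)$.

Integrating $\Th(\xi)$ along rays gives the \emph{angular form} $\eta$ on the bundle of rays in $\xi$. It has fibre integral $1$, is invariant under $z\mapsto-z$, and satisfies $d\eta=-e(\xi)$. For the trivial bundle it is the form $\vol(z)$ pulled back from the normalised round volume form of the sphere. Neither $\eta$ nor the characteristic forms change if we rescale the metric by a positive function and transport the connection accordingly. From now on a \emph{connection} means a metric and a metric connection, up to such rescaling.

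\begin{lemma}\label{lem:gauss}
Let $\xi=\xi'\oplus\xi''$ be an orthogonal decomposition into oriented subbundles of even rank, not necessarily parallel. Then the integral of $\Th(\xi)$ over the fibres of $\xi'$ is the Euler form of $\xi''$ with its projected connection.
\end{lemma}

\begin{proof}
Choose a local orthonormal frame $f_a$ of $\xi'$, and let $\beta_a$ be the $\xi''$-component of $\nabla f_a$. On $\xi'$ we have $\nabla z=\nabla'z+\sum_az_a\beta_a$. The differentials $dz_a$ occur only in $\nabla'z$, and taking all of them uses up the top exterior power of $\xi'$. So only the component $F_0$ of $F$ in $\Lambda^2\xi''$ contributes. The Gaussian integral over the $z_a$ leaves a constant multiple of $\int^B\exp(-F_0-\frac12\sum_a\beta_a^2)$. By the Gauss equation, $F_0+\frac12\sum_a\beta_a^2$ is the curvature of $\xi''$. The constant is the same as in the case $\beta_a=0$, where the claim follows from multiplicativity.
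\end{proof}

Now let $\xi$ have rank $2n$. For a set $A$ with at least two elements, let $C_A(\xi)$ be the bundle of compactified configurations of points indexed by $A$ in the fibres of $\xi$, modulo translations and dilations.

\begin{proposition}\label{prop:anomaly}
Let $\gamma$ be a graph in the ordinary sense, without loops, with vertex set $A$. The fibre integral over $C_A(\xi)$ of $\prod_{xy\in\gamma}\eta(x-y)$ is identically zero, unless $A$ has two elements and $\gamma$ is a single edge.
\end{proposition}

\begin{proof}
If $\gamma$ is disconnected, then at each interior point a translation of one component gives a non-zero vertical tangent vector in the kernel of the integrand. So the integral vanishes.

Suppose that $\gamma$ is connected, with edge set $\mathsf E$ of size at least two. Orient the edges. The coboundary identifies $\bR^A/\bR$ with a subspace $\mathsf B\subset\bR^{\mathsf E}$, whose orthogonal complement is the space $\mathsf Z$ of cycles. Regard $t\in(0,\infty)^{\mathsf E}$ as a diagonal matrix. Writing each $\eta$ as an integral along rays, our integral becomes, up to sign, the fibre integral of the pullback of $\Th(\xi\otimes\bR^{\mathsf E})$ along
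\[\big((\xi\otimes\mathsf B)\times(0,\infty)^{\mathsf E}\big)/\bR_{>0}\lra\xi\otimes\bR^{\mathsf E},\qquad(z,t)\longmapsto tz,\]
where $\bR_{>0}$ scales $z$ and $t$ inversely. This integral converges absolutely. Indeed, if we use the lengths $t_{xy}|x-y|$ as coordinates, the integrand extends smoothly to $C_A(\xi)\times[0,\infty)^{\mathsf E}$ and has Gaussian decay.

We may therefore normalise $t$ to lie in the open simplex $\sigma$ and integrate over $z$ first. Over $\sigma$ there is an orthogonal decomposition $\bR^{\mathsf E}=t\mathsf B\oplus t^{-1}\mathsf Z$. By Lemma \ref{lem:gauss} we are left with $\pm\int_\sigma e(\xi\otimes t^{-1}\mathsf Z)$.

Let the columns of a matrix $Z$ be a basis of $\mathsf Z$. The frame $t^{-1}Z$ has Gram matrix $G=Z^{\top}t^{-2}Z$. As $t$ is diagonal, the projected connection has matrix $G^{-1}Z^\top t^{-1}d(t^{-1})Z=\frac12\theta$, where $\theta=G^{-1}dG$. Its curvature is $F'=-\frac14\theta^2$. The trace of a positive even power of a matrix of $1$-forms is zero, so $\mathrm{tr}(F'^k)=0$ for all $k>0$.

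The Pfaffian of $F\otimes1+1\otimes F'$ is invariant under conjugating $F'$ by the full orthogonal group, because $\xi$ has even rank. So it depends on $F'$ only through these traces, and hence $e(\xi\otimes t^{-1}\mathsf Z)=e(\xi)^{\dim\mathsf Z}$. This has no component along $\sigma$, and $\dim\sigma>0$.
\end{proof}

\subsection{Propagators}

Fix $g$, and let $M=\bR^{2n}\#W_g$, with the connected sum formed in the open unit ball. Choose pairwise disjoint closed round discs $D_1,D_2,\ldots\subset S^{2n-1}$. Put
\[O_j=\{tz\mid z\in\mathrm{int}(D_j),\ 1\leq t<2\},\]
choose a closed round ball $B_j$ in the interior of $O_j$, and let $V_j=B_j\#W_j$.

For a finite set $T$ of positive integers, let $M_T$ be obtained from $M$ by replacing $B_j$ with $V_j$ for each $j\in T$. It has genus $g_T=g+\sum_{j\in T}j$, and
\[H_T=H^n_c(M_T;\bQ)=H(g)\oplus\bigoplus_{j\in T}H(j).\]
Let
\[Z_T=\{|x|\geq1\}\setminus\bigcup_{j\in T}O_j\ \subset\ M_T,\]
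and let $N_T$ be the closure of its complement. After rounding corners, $N_T$ is $W_{g_T}$ minus an open disc. Define $r\colon M_T\to[2,\infty)$ to be $\max(|x|,2)$ on $Z_T$ and $2$ on $N_T$.

Let $\Diff_T$ be the simplicial group of smooth families of diffeomorphisms of $M_T$ which are the identity near $Z_T$. Let $\Tor_T$ be the subgroup acting trivially on $H_T$. As a model for $B\Tor_T\simeq B\Tor(W_{g_T},D^{2n})$ we take $W\Diff_T/\Tor_T$, where $W\Diff_T$ is the standard contractible free $\Diff_T$-space. The group $G'_{g_T}$ acts freely on it. A $p$-simplex determines a smooth $M_T$-bundle $E\to\Delta^p$, trivialised near $Z_T$, in which $H^n_c$ of each fibre is identified with $H_T$.

Write $C_A(E)$ for the fibrewise configuration space of points indexed by $A$, compactified along the diagonals as in \cite{AS}. It maps properly to the fibre product $E^A$. The boundary of $C_2(E)$ is the bundle of rays in $T_\pi E$.

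\begin{definition}
A \emph{propagator} on $E$ consists of the following.
\begin{enumerate}[(i)]
\item A connection on $T_\pi E$.
\item Closed $n$-forms $\epsilon(v)$ on $E$ with compact support, linear in $v\in H_T$, such that $\epsilon(v)$ represents $v$ on each fibre.
\item A $(2n-1)$-form $P$ on $C_2(E)$, invariant under interchanging the two points, with
\[P|_{\partial C_2(E)}=\eta+\tau,\qquad dP=-\Theta,\qquad\text{where }\Theta=\sum_i\epsilon(a_i)\times\epsilon(a_i^\#)\]
and $\tau$ is pulled back from $E$.
\end{enumerate}
\end{definition}

It follows that $d\tau=e-\Theta|_\Delta$, and that $dP=\delta_\Delta-\Theta$ as currents on $E^2$.

Choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ which is $0$ on $[0,1/3]$ and $1$ on $[1/2,\infty)$. On $C_2(\bR^{2n}\setminus0)$ define
\[P_0(x,y)=\vol\Big(\chi\big(\tfrac{|x|}{|y|}\big)x-\chi\big(\tfrac{|y|}{|x|}\big)y\Big).\]
This form is closed and symmetric. It equals $\vol(x-y)$ if $\frac12\leq|x|/|y|\leq2$, and equals $\vol(x)$ if $|x|\geq3|y|$. We call a propagator \emph{standard} if
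\begin{enumerate}[(a)]
\item near $Z_T$ the connection is the Euclidean one and $\epsilon=0$,
\item $P=P_0$ near $Z_T\times Z_T$, and
\item $P(x,y)=\vol(x)$ near the set where $r(x)\geq4r(y)$.
\end{enumerate}
Let $X_T$ be the simplicial set of simplices of $B\Tor_T$ equipped with a standard propagator.

\begin{lemma}\label{lem:exist}
The map $X_T\to B\Tor_T$ is a trivial fibration.
\end{lemma}

\begin{proof}
We must extend a standard propagator from $\partial\Delta^p$ to $\Delta^p$, and may take $E=M_T\times\Delta^p$. Connections extend using a partition of unity. The groups $H^*_c(M_T\setminus Z_T)=H^*_c(M_T)$ are concentrated in degrees $n$ and $2n$. For $p>0$ the obstruction to extending $\epsilon(v)$ lies in $H_c^{n+1-p}(M_T)$. This group vanishes unless $p=1$, when the obstruction is the difference of the classes at the two ends, which is zero.

The form $P$ is prescribed near the complement of $Y=\{r<8\}^2\setminus Z_T^2$. The set $Z_T\cap\{r<8\}$ is a half-open collar, so has no compactly supported cohomology. Hence $H^*_c(Y)\cong H^*_c(M_T\times M_T)$, which vanishes below degree $2n$ and is $H_T\otimes H_T\otimes\bR$ in degree $2n$.

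Call a form on $C_2(E)$ \emph{basic} if its restriction to $\partial C_2(E)$ is pulled back from $E$. By excision, the basic forms which are compactly supported over $Y$ and vanish over $\partial\Delta^p$ compute $H_c^{*-p}(Y)$.

Choose an extension $P'$ satisfying every condition except $dP'=-\Theta$. This is possible because the other conditions are local and affine. As $d\eta=-e$, the closed form $dP'+\Theta$ is basic, and it defines a class in $H_c^{2n-p}(Y)$. For $p>0$ this group is zero. For $p=0$ the class is detected by integrating against the forms $\epsilon(v)\times\epsilon(v')$. The term $\Theta$ contributes $\int\epsilon(v)\epsilon(v')$, and by Stokes' theorem $dP'$ contributes the negative of this. So the class always vanishes. We correct $P'$ by a basic form and average over the interchange of the two points.
\end{proof}

\subsection{Stabilisation}\label{sec:stab}

For each $j$ fix a smooth map $\col\colon V_j\to B_j$ which is the identity on a collar of the boundary and sends no other points into that collar. Fix also a propagator on $V_j$, over a point, with the following properties.
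\begin{enumerate}[(a)]
\item The connection is induced by an embedding of $V_j$ as a hypersurface in $B_j\times\bR$, equal to $B_j\times\{0\}$ near the boundary.
\item The forms $\epsilon(v)$ are supported in the interior.
\item We have $P(x,y)=\vol(\col(x)-\col(y))$ near $\partial(V_j\times V_j)$.
\end{enumerate}
It exists by the proof of Lemma \ref{lem:exist}. The curvature of a hypersurface has the form $F=\beta\beta^\top$ for a column $\beta$ of $1$-forms. So $F^2=0$, and \emph{the Pontrjagin forms of $V_j$ vanish}.

Let $E$ be a $p$-simplex of $X_T$, let $T'\supseteq T$ be finite, and let $\rho_j\colon\Delta^p\to[1,\infty)$ be smooth functions for $j\in T'\setminus T$. The balls $\rho_jB_j$ are disjoint and lie in the interior of $Z_T$. Replace each of them by $V_j$, glued in by the dilation $x\mapsto\rho_jx$. This gives an $M_{T'}$-bundle $E^\rho$ with a map $\col\colon E^\rho\to E$.

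We define a propagator on $E^\rho$. On $V_j$, and on pairs of points both in $V_j$, we use the fixed data, extending $\epsilon(v)$ by zero for $v\in H(j)$. Everywhere else we use the pullback of the data on $E$ along $\col$. These fit together, because on $\rho_jB_j\times\rho_jB_j$ we have $P=\vol(x-y)$, and this form is unchanged by a dilation even if it depends on the point of $\Delta^p$.

If all $\rho_j=1$ then the result is a simplex of $X_{T'}$. This makes $T\mapsto X_T$ into a functor, covering the maps induced by the inclusions $\Tor_T\subset\Tor_{T'}$.

\subsection{The integrals}

Let $\Gamma\in\cG^\circ(H_{T'})$ be a graph with vertex set $A$. We define a form $\alpha_\Gamma$ on $C_A(E^\rho)$ by the substitutions
\[u_x\mapsto u(x),\qquad v_x\mapsto\epsilon(v)(x),\qquad P_{xy}\mapsto P(x,y),\qquad P_{xx}\mapsto\tau(x),\]
where $u(x)$ is the Chern--Weil form of $u$ and $x\neq y$. We allow $T'=T$, in which case $E^\rho=E$. We extend $r$ to $E^\rho$ by composing with $\col$, and put $r_m=2\cdot5^m$.

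\begin{lemma}\label{lem:support}
If $\Gamma$ has at most $m$ vertices, then $\alpha_\Gamma$ vanishes at every configuration containing a point with $r>r_m$.
\end{lemma}

\begin{proof}
One of the $m$ disjoint intervals $[2\cdot5^i,8\cdot5^i]$, for $0\leq i<m$, contains no value of $r$ on the configuration. Let $A'\neq\varnothing$ be the set of vertices lying beyond that interval. Let $\alpha'$ be the product of the factors of $\alpha_\Gamma$ which involve a vertex of $A'$. We show that $\alpha'=0$ near this configuration.

An edge from $x\in A'$ to $y\notin A'$ contributes $\vol(\col(x))$, as $r(x)>4r(y)$. The other factors of $\alpha'$ are given by $P_0$, the Euclidean connection, the maps $\col$ and the fixed forms on the $V_j$. So $\alpha'$ depends only on the points of $A'$, each in $\bR^{2n}$ or in some $V_j$, and on $\rho_j$ for those $V_j$ which contain a point of $A'$. It is therefore locally pulled back from a manifold of dimension at most $(2n+1)|A'|$.

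If some label in $A'$ involves a Pontrjagin class then $\alpha'=0$. Otherwise $s(x)\geq3/2$ for all $x\in A'$, by Lemma \ref{lem:degrees}. Each end of an edge at a vertex of $A'$ contributes at least $n-\frac12$ to the degree of $\alpha'$. So this degree is at least $\sum_{x\in A'}(2n+s(x))>(2n+1)|A'|$, and again $\alpha'=0$.
\end{proof}

In particular $\alpha_\Gamma$ has compact support. We let $I(\Gamma)\in\Omega^*(\Delta^p)$ be its fibre integral. The fibres of $E^\rho$ have even dimension, so this does not depend on an ordering of $A$.

\begin{proposition}\label{prop:stokes}
The map $I\colon\cG^\circ(H_{T'})\to\Omega^*(\Delta^p)$ is a map of cdga's, and is natural in the simplex.
\end{proposition}

\begin{proof}
Naturality is clear, and multiplicativity is Fubini's theorem. For the differential we use Stokes' theorem. As $dP=-\Theta$ and $d\tau=e-\Theta|_\Delta$, the integral of $d\alpha_\Gamma$ gives the terms of \eqref{eq:d} which cut an edge or contract a loop.

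The faces of codimension one of $C_A(E^\rho)$ are indexed by the subsets $A'\subseteq A$ with at least two elements. The interior of such a face is the interior of the bundle $C_{A'}(T_\pi E^\rho)$ over the configurations indexed by $A/A'$. On it $P(x,y)$ becomes $\eta(x-y)+\tau$ for distinct $x,y\in A'$, and all other factors are pulled back from the base. Expand the product and apply Proposition \ref{prop:anomaly}. The only terms left are those where $A'=\{x,y\}$ is an edge and $P(x,y)$ is replaced by $\eta$. They give the contractions of the edges which are not loops. The sign is that of the identity $dP=\delta_\Delta-\Theta$, which is the sign in \eqref{eq:d}.
\end{proof}

We obtain $G'_{g_T}$-equivariant maps $I\colon\cG^\circ(H_T)\to\Omega^*(X_T)$.

The form $I(\kappa_c(v_1\otimes\cdots\otimes v_r))$ represents the twisted Miller--Morita--Mumford class of the same name. To see this, add a point at infinity to each fibre. Then $\epsilon(v)$ represents $\iota(v)$. The Chern--Weil forms of the generators of $\cV$, extended by zero, differ from the characteristic classes of the closed bundle only in degree $2n$, by multiples of the class dual to the section at infinity. That class annihilates itself and all our compactly supported forms. So the difference only matters when $r=0$ and $|c|=2n$, and such a vertex is excluded.

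It remains to define $I(y_i)$. The form $I(\kappa_{\cL_i})$ is unchanged on passing from $E$ to $E^\rho$, because over $V_j$ its integrand has degree $>2n$ and is pulled back from $V_j$. So it defines a form on $X_\infty=\colim_TX_T$, invariant under the free action of $G_\infty=\colim_TG'_{g_T}$. By Atiyah's theorem \cite{Ati} (see \cite[Section 1.1]{KRW}) its class on $X_\infty/G_\infty$ is pulled back along the classifying map $f$ to $BG_\infty$. Write
\[I(\kappa_{\cL_i})=f^*\sigma_i+d\zeta_i\]
with $\sigma_i$ closed, choose a primitive $\zeta'_i$ of $\sigma_i$ on $EG_\infty$, and put $I(y_i)=\zeta_i+\tilde f^*\zeta_i'$, where $\tilde f\colon X_\infty\to EG_\infty$ covers $f$. An element of $G_\infty$ changes $\zeta'_i$ by a closed form of positive degree on a contractible space, so changes $I(y_i)$ by an exact form.

We have now constructed maps of cdga's
\[\phi_T\colon\cG(H_T)\lra\Omega^*(X_T).\]
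They commute up to homotopy with each element of $G'_{g_T}$, and induce $\Psi$ on cohomology in height zero.

\section{The cohomology of the Torelli space}

The space $B\Tor(W_g,D^{2n})$ is nilpotent \cite[Theorem C]{KRWalg} and has finite-dimensional rational cohomology in each degree \cite{Kup}. So each $X_T$ has a rational minimal model of finite type, whose indecomposables in degree $N\geq2$ are dual to $\pi_N(X_T)\otimes\bQ$ \cite{Sul}.

For a connected Sullivan algebra $\cA$ of finite type, let $L(\cA)$ be the chain complex dual to $Q\cA$. Let $\langle\cA\rangle$ be the simplicial set of cdga maps $\cA\to\Omega^*(\Delta^\bullet)$, which has a single vertex. The reduced forms on the circle are quasi-isomorphic to the square-zero algebra $\bR\,dt$. So the loop space of $\langle\cA\rangle$ is naturally equivalent to the simplicial vector space of chain maps $Q\cA\to\Omega^*(\Delta^\bullet)\,dt$. For a finite diagram of such algebras we therefore have
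\begin{equation}\label{eq:holim}
\pi_N\big(\holim\langle\cA_\bullet\rangle\big)\cong H_N\big(\holim L(\cA_\bullet)\big)\otimes\bR\qquad(N\geq2),
\end{equation}
compatibly with Mayer--Vietoris sequences. In particular $\phi_T$ induces maps
\begin{equation}\label{eq:pi}
\pi_N(X_T)\otimes\bR\lra H_N(L(\cG(H_T)))\otimes\bR\qquad(N\geq2).
\end{equation}
They are dual to the maps on indecomposables of minimal models.

\subsection{The stable range}

The integrals are real, and the following notion will let us return to $\bQ$. Let $U$ and $U'$ be finite-dimensional rational vector spaces. We call an isomorphism $f\colon U\otimes\bR\to U'\otimes\bR$ \emph{triangular} if there are finite filtrations of $U$ and $U'$ which correspond under $f$, such that $f$ is rational on the associated graded. This property is inherited by duals, tensor products and extensions, and by rational subquotients which correspond under $f$. So in the situation of the five lemma, with rational exact sequences as rows, the middle map is triangular if the other four are.

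\begin{lemma}\label{lem:stable}
For each $N\geq2$ the map \eqref{eq:pi} is a triangular isomorphism if $g_T$ is large enough.
\end{lemma}

\begin{proof}
Let $f\colon\cM\otimes\bR\to\cM'\otimes\bR$ be the map of minimal models induced by $\phi_T$. By Proposition \ref{prop:vanish} and Theorem \ref{thm:KRW}, for large $g_T$ it induces an isomorphism on cohomology in degrees $\leq N+1$, namely $\Psi\otimes\bR$. It is then an isomorphism on the subalgebras generated in degrees $\leq N$.

Filter $\cM$ as follows. Let $\cM_0=\bQ$. If $i$ is the lowest degree in which $\cM_a\neq\cM$, let $\cM_{a+1}$ be generated by $\cM_a$ and the elements $x$ of degree $i$ with $dx\in\cM_a$. This exhausts each degree in finitely many steps. It corresponds under $f$ to the same filtration of $\cM'$ as long as $i\leq N$. The algebra $\cM_{a+1}$ is freely generated over $\cM_a$ by $H^i(\cM/\cM_a)$, and there is an exact sequence
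\[H^i(\cM)\lra H^i(\cM/\cM_a)\lra H^{i+1}(\cM_a).\]
On the left $f$ is rational, and on the right it is triangular by induction. So it is triangular on the new generators, and hence on $\cM_{a+1}$ in each degree.
\end{proof}

\subsection{Descent to small genus}

\begin{proposition}\label{prop:descent}
For $T=\varnothing$ the map \eqref{eq:pi} is a triangular isomorphism for every $N\geq2$.
\end{proposition}

\begin{proof}
Choose $k\geq2$ such that
\[\ell=k(n-2)-2n+3>N.\]
By Lemma \ref{lem:stable} there is a set $J$ of $k$ positive integers such that \eqref{eq:pi} is a triangular isomorphism in degrees $2,\ldots,N+k$ for all non-empty $T\subseteq J$.

Put $m=2(N+k+2)$. Let $\cG_T^m\subset\cG(H_T)$ be the sub-cdga generated by the $y_i$ and the connected graphs with at most $m$ vertices. By Lemma \ref{lem:degrees} it agrees with $\cG(H_T)$ in degrees $\leq N+k+2$. Write $L_T=L(\cG_T^m)$.

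\smallskip
\noindent\emph{Step 1: a map of cubes.} For $T\subseteq J$ let $\widetilde X_T$ be the homotopy colimit of the $X_{T'}$ over $T'\subseteq T$. A $p$-simplex is a chain $T_0\subseteq\cdots\subseteq T_p\subseteq T$ together with a $p$-simplex $E$ of $X_{T_0}$. The projection $\widetilde X_T\to X_T$ is a natural weak equivalence, and the constant chain at $T$ gives a section $X_T\subset\widetilde X_T$.

To a simplex of $\widetilde X_J$ we associate the $M_J$-bundle $E^\rho$ defined as follows. For $j\in J\setminus T_0$, the function $\rho_j$ is affine. Its value at the $a$th vertex is $1$ if $j\in T_a$, and is $r_m$ otherwise. This is compatible with the simplicial operators, since the maps $X_{T_0}\to X_{T_a}$ were defined by taking $\rho_j=1$. So Proposition \ref{prop:stokes} gives a map of cdga's
\[\psi\colon\cG_J^m\lra\Omega^*(\widetilde X_J),\]
where $\psi(y_i)$ is the pullback of $I(y_i)$ from $X_J$.

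Over $\widetilde X_T$ we have $\rho_j=r_m$ for all $j\in J\setminus T$, so these $V_j$ lie in the region $r>r_m$. By Lemma \ref{lem:support}, every generator with a leg in one of these $H(j)$ is sent to a form vanishing on $\widetilde X_T$. Hence $\psi$ induces maps $\cG_T^m\to\Omega^*(\widetilde X_T)$, natural in $T$. Over $X_T\subset\widetilde X_T$ the bundles $E^\rho$ and $E$ agree, with their propagators, in the region $r\leq r_m$. So by the same lemma the restriction of this map to $X_T$ is $\phi_T$. We obtain a map of cubes
\[\widetilde X_T\lra\langle\cG_T^m\rangle,\qquad T\subseteq J,\]
which we base at a vertex of $X_\varnothing$. At each $T$ it induces \eqref{eq:pi} in degrees $\leq N+k$. Consider the resulting commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
\pi_N(X_\varnothing)\otimes\bR&\lra&H_N(L_\varnothing)\otimes\bR\\
\big\downarrow&&\big\downarrow\\
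\pi_N\big(\holim\limits_{\varnothing\neq T\subseteq J}\widetilde X_T\big)\otimes\bR&\lra&H_N\big(\holim\limits_{\varnothing\neq T\subseteq J}L_T\big)\otimes\bR.
\end{array}
\end{equation}

\noindent\emph{Step 2: the left map is an isomorphism.} We use the following theorem \cite[Theorem B]{GK}. Let $Y$ be a manifold of dimension $d>3$. Let $Y_1,\ldots,Y_k$, with $k\geq2$, be compact manifold triads whose parts $\partial_0Y_j$ are disjointly embedded in $\partial Y$, and suppose that $Y_j$ has handle dimension $q_j$ relative to $\partial_0Y_j$. Then the cube of spaces of embeddings $\bigsqcup_{j\in S}Y_j\hookrightarrow Y$ fixed on the $\partial_0Y_j$ is $(3-d+\sum_j(d-q_j-2))$-cartesian.

Take $Y=N_J$, and let $Y_j$ be the closure of $O_j$ with $B_j$ replaced by $V_j$. It meets $\partial N_J$ in a disc, and is obtained from a collar on this disc by attaching $n$-handles. So the cube of embedding spaces is $\ell$-cartesian. By isotopy extension, $\Diff_T$ is equivalent to the fibre of the restriction map from $\Diff_J$ to the space of embeddings of $\bigsqcup_{j\in J\setminus T}Y_j$. The total fibre of the cube $T\mapsto\Diff_T$ is thus the loop space of an $(\ell-1)$-connected space. Hence $\Diff_\varnothing\to\holim_{T\neq\varnothing}\Diff_T$ is an isomorphism on $\pi_{N-1}$. The double loop space of $\widetilde X_T$ is naturally equivalent to the loop space of $\Diff_T$, so the claim follows.

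\smallskip
\noindent\emph{Step 3: the right map is an isomorphism.} As a graded vector space, $L_T$ splits according to the set of $j\in T$ for which a graph has a leg in $H(j)$. So the total cofibre of the cube $L_\bullet$ is dual to the span of the connected graphs having a leg in every $H(j)$ with $j\in J$. By Lemma \ref{lem:degrees} it lies in degrees $\geq(n-1)k-2n+3$. The total fibre is its $k$-fold desuspension, which lies in degrees $\geq\ell>N$.

\smallskip
\noindent\emph{Step 4: the bottom map.} The homotopy limit of a punctured $k$-cube is built by homotopy pullbacks, nested to depth $k-1$. By \eqref{eq:holim} and the five lemma, each pullback lowers by at most one the upper end of the range of degrees $\geq2$ in which we have triangular isomorphisms. By the choice of $J$, the bottom map of \eqref{eq:square} is a triangular isomorphism. The vertical maps are rational isomorphisms, so the top map is a triangular isomorphism too.
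\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Let $\cM$ and $\cM'$ be rational minimal models of $\cG_g$ and $X_\varnothing$, and let $f\colon\cM\otimes\bR\to\cM'\otimes\bR$ be induced by $\phi_\varnothing$. By Proposition \ref{prop:descent} it is a triangular isomorphism on indecomposables in degrees $\geq2$.

For degree one we use Kreck's exact sequence \cite{Kre}
\[0\lra\Theta_{2n+1}\lra\pi_1(X_T)\lra\mathrm{Hom}\big(H_n(M_T;\bZ),S\pi_n\mathrm{SO}(n)\big)\lra0,\]
which is compatible with stabilisation. The group $\Theta_{2n+1}$ of homotopy spheres is finite. The image $S\pi_n\mathrm{SO}(n)$ of $\pi_n\mathrm{SO}(n)$ in $\pi_n\mathrm{SO}(n+1)$ has rank one if $n\equiv3\bmod4$, and is finite otherwise. So the indecomposables of $\cM'$ in degree one are $H^1(X_\varnothing;\bQ)$. By Lemma \ref{lem:degrees}(iii) this has the same dimension as $H^1(Q\cG_g)=H^1(\cG_g)$, and $f$ is given there by $\Psi$. Furthermore $H^1(X_T;\bQ)\to H^1(X_\varnothing;\bQ)$ is onto. Taking $g_T$ large and using Theorem \ref{thm:KRW}, we see that the classes $\kappa_{p_{(n+1)/4}}(v)$ span $H^1(X_\varnothing;\bQ)$. Thus $f$ is a rational isomorphism on indecomposables of degree one.

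It follows that $f$ is an isomorphism, which proves the theorem over $\bR$. Filtering by word length shows that $f$ is triangular on $\cM$ in each degree, and we choose filtrations which exhibit this. Let $\mathcal Z$ be the affine scheme of cdga maps $\cM\to\cM'$ which
\begin{enumerate}[(i)]
\item preserve these filtrations and agree with $f$ on the associated graded, and
\item on cohomology are $G'_g$-equivariant and restrict to $\Psi$ on $R_g$.
\end{enumerate}
These conditions are defined over $\bQ$, and $f$ is a real point of $\mathcal Z$. So $\mathcal Z$ is a torsor under the corresponding group of automorphisms of $\cM$. By (i) this group is a closed subgroup of a countable product of unipotent groups. A torsor over $\bQ$ under such a pro-unipotent group has a rational point. This gives a rational isomorphism $\cM\cong\cM'$ satisfying (ii). As $\cG_g$ is a Sullivan algebra, the resulting zigzag is represented by a quasi-isomorphism $\cG_g\to A_{PL}(B\Tor(W_g,D^{2n}))$.\qed

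\section{Example: genus zero}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:A} the group in question is dual to $H^j(Q\cG_0)$; for $j=1$ both vanish. There are no legs. The differential preserves the Pontrjagin factors of the labels, so $Q\cG^\circ(0)=Q'\oplus Q''$ as complexes, where $Q'$ is spanned by the graphs in which some label involves a Pontrjagin class.

By Lemma \ref{lem:labels}, $H^*(Q')$ has a basis given by the $\kappa_{p_i}$ with $n/2<i<n$. By the same lemma with $\Pi=\{e\}$, the graphs in $Q''$ with a non-trivial label span an acyclic subcomplex. The quotient of $Q''$ by it is $\GC_{2n}$. Hence
\[H^*(Q\cG^\circ(0))\cong H^*(\GC_{2n})\oplus\bQ\{\kappa_{p_i}\mid n/2<i<n\}.\]

If $c$ and $c'$ have positive degree, then $\kappa_{cc'}$ is the differential of the edge with ends labelled by $c$ and $c'$. So the class of $dy_i=\kappa_{\cL_i}$ is a non-zero multiple of $\kappa_{p_i}$ for $i<n$, and is zero for $i\geq n$. Adjoining the $y_i$ therefore kills the second summand, and creates one class in each degree $4i-2n-1$ with $i\geq n$.
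\end{proof}

\section{Explicit ranges}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A}, $\Psi$ is the inclusion of the height zero part of $H^*(\cG_g)$. Projection onto this part is a ring homomorphism, which proves (i). Part (ii) is Proposition \ref{prop:vanish}.

For (iii), let $\alpha_1,\ldots,\alpha_g,\beta_1,\ldots,\beta_g$ be a symplectic basis of $H(g)$, and consider the graph
\[\Gamma=P_{xy}\,(\alpha_1)_x(\alpha_2)_x\,(\alpha_1)_y(\alpha_2)_y.\]
It is fixed by interchanging $x$ and $y$, so is non-zero. As $n$ is odd, a vertex with a repeated leg vanishes, so
\[d\Gamma=\pm2\sum_{i=3}^g\kappa_1(\alpha_1\otimes\alpha_2\otimes\alpha_i)\,\kappa_1(\alpha_1\otimes\alpha_2\otimes\beta_i).\]
The factors in this sum have odd degree. Hence
\[z=\Gamma\cdot\prod_{i=3}^g\kappa_1(\alpha_1\otimes\alpha_2\otimes\alpha_i)\]
is a non-zero cocycle of height one and degree $ng-1$.

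We claim that $z$ is not exact, even in the quotient of $\cG_g$ by the $y_i$ and all graphs with a non-trivial label. The number of $\alpha$-legs minus the number of $\beta$-legs is preserved by $d$, and for $z$ it is $3g-2$. A primitive of $z$ could be taken to consist of graphs with this same value, with two edges, and of total weight $ng$. But an unlabelled vertex has $\val(x)\leq3w(x)/n$, so such a graph has at most $3g-4$ legs. Thus $H^{ng-1}(\cG_g)$ is non-zero in height one, and $\Psi$ is not surjective in this degree.
\end{proof}

\end{document}
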